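\documentclass[preprint,amsmath,amssymb,aps,physrev]{revtex4-2}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Exact line shape and attenuation of long-wavelength sound in media with long-range correlated disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the line shape and the attenuation rate of long-wavelength sound in elastic media with power-law correlated disorder of arbitrary contrast, in dimensions $d=2,3$. The density and the Lam\'e moduli are nonlinear functions of a Gaussian field whose covariance decays as $r^{-\beta}$. We prove that the longitudinal and transverse lines are Lorentzian, with $\Gamma\propto q^{1+\beta}$ for $1<\beta<d$ and $\Gamma\propto q^{d+1}\ln(1/q)$ for $\beta=d$. For $\beta<1$ the Born rate diverges, and the line is instead a stable law of index $2-\beta$ and width proportional to $q^{2/(2-\beta)}$. All amplitudes are given exactly by the response of the homogenized density and moduli to a uniform shift of the field. As a consequence, Rayleigh's law can fail at arbitrarily weak disorder even when the moduli have integrable correlations.
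\end{abstract}

\maketitle

\section{Introduction}

Static disorder damps sound even in a perfectly harmonic solid. For short-ranged disorder, a wave of small wavenumber $q$ is expected to decay exponentially at the Rayleigh rate $\Gamma\propto q^{d+1}$. Simulations of glasses support this law at the smallest $q$ \cite{Mizuno,Kapteijns}. A logarithmic enhancement has also been reported, and attributed to power-law correlations of the elastic constants \cite{Gelin}.

The available theories are approximate. Cui and Wang \cite{CuiWang} computed the Born self-energies for weak, uncorrelated fluctuations of the Lam\'e moduli and the density. They found Rayleigh damping with an amplitude set by the variances, and left correlated and strong disorder for future work. Power-law correlations have been treated by replica field theory, for scalar waves \cite{John} and for elastic waves \cite{CuiZaccone}. In the weak-scattering limit these treatments predict modified power laws and logarithms. However, fluctuating elasticity can greatly underestimate the damping \cite{Caroli}, and nonaffine relaxation matters quantitatively \cite{Szamel}.

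The rigorous results known to us do not reach the damping time of such a medium. Long-time homogenization \cite{Benoit,DGR} allows arbitrary contrast, but for correlations $r^{-\beta}$ its error bounds are small for at most about $q^{-\beta/2}$ periods, before any decay is visible. Kinetic limits such as Ref.~\cite{LS} require weak, short-ranged disorder. Fractional Brownian phases have been derived for layered media \cite{Marty} and in paraxial regimes \cite{GomezPinaud,Borcea}. At fixed contrast in several dimensions, the static fluctuations of the effective moduli are understood \cite{DFG}.

In this work we remove the assumptions of weak and of uncorrelated disorder together. For the full vector wave equation, with both elastic and density disorder, we prove limit laws for the line shape and the velocity correlation on the damping time scale, with exact amplitudes. The result covers $0<\beta\le d$, except for the marginal value $\beta=1$. It shows when the Born formula survives with renormalized vertices, when it gives the wrong exponent, and when no Lorentzian exists. Our use of the noncommutative Khintchine inequality and of resolvent concentration follows the strategy of Black, Drogin and Hern\'andez for the weakly disordered Anderson model \cite{BDH}. We combine it with the regularity theory of Gloria, Neukamm and Otto \cite{GNO}.

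Section II defines the model and states the result. Section III reduces the proof to a limit for the Green function, which is derived in the Appendices. Section IV discusses consequences, and Sec.~V concludes.

\section{Formalisms}

\subsection{Heterogeneous elasticity with correlated disorder}
The displacement field in dimension $d=2$ or $3$ obeys
\begin{equation}
\rho\,\partial_t^2u=-Lu,\qquad
Lu=-\nabla(A\,\nabla\!\cdot u)-\nabla\!\cdot\![B(\nabla u+\nabla u^T)]\equiv-\nabla\!\cdot\mathsf C\nabla u .
\end{equation}
The coefficients $A(g(x))$, $B(g(x))$ and $\rho(g(x))$ depend on a centered stationary Gaussian field $g$. The functions $A,B,\rho$ are $C^2$, bounded, and have bounded first and second derivatives. We require that $\rho$, $B$ and $dA+2B$ be bounded below by a positive constant. No smallness is assumed.

The covariance $c(x)=\av{g(0)g(x)}$ is smooth and radial, with $c(0)=1$ and
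\begin{equation}
|\nabla^mc(x)|\le C_m(1+|x|)^{-\beta-m}\quad(m\ge0),\qquad
\lim_{|x|\to\infty}|x|^\beta c(x)=\kappa>0 .
\label{cov}
\end{equation}
An example is $c(x)=(1+|x|^2)^{-\beta/2}$.

Let $n$ be a unit vector, and let $e$ be a unit polarization parallel ($\nu=L$) or orthogonal ($\nu=T$) to $n$. For the initial data $u=0$, $\partial_tu=e\,e^{iqn\cdot x}$, the velocity correlation is
\begin{equation}
C_\nu(q,t)=\av{e\cdot\partial_tu(0,t)} .
\end{equation}
This is the infinite-volume form of the quantity measured in Ref.~\cite{CuiWang}.

The average of the Green function $G(z)=(L-z\rho)^{-1}$ is a Fourier multiplier $\sum_\mu G_\mu(|p|,z)P^\mu(p)$, where $P^L$ and $P^T$ are the longitudinal and transverse projectors. With $\bar\rho=\av{\rho}$, we call
\begin{equation}
\frac{2\bar\rho\,\omega}{\pi}\,\im G_\nu(q,\omega^2+i0)\,d\omega
\label{line}
\end{equation}
the sound line. Up to a smooth prefactor it is the dynamical structure factor.

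\subsection{Response of the homogenized medium}
Let $\bar A(s),\bar B(s),\bar\rho(s)$ be the static homogenized coefficients of the medium in which $g$ is replaced by $g+s$. The sound speeds are $v_L^2=(\bar A+2\bar B)/\bar\rho$ and $v_T^2=\bar B/\bar\rho$. Quantities without an argument are taken at $s=0$, and a dot denotes $d/ds$ at $s=0$.

The variational formula for the homogenized tensor \cite{JKO} gives
\begin{equation}
\dot{\mathsf C}=\av{\mathsf E^T\mathsf C'(g)\,\mathsf E},\qquad \dot\rho=\av{\rho'(g)} .
\label{dotC}
\end{equation}
Here $\mathsf E(x)$ maps a macroscopic displacement gradient to the relaxed local one. It therefore includes all nonaffine motion. The same tensor $\dot{\mathsf C}$ governs the static fluctuations in Ref.~\cite{DFG}. We define the vertex
\begin{equation}
\mathcal V(p)=\dot A\,(n\cdot e)\,p+\dot B\,[(p\cdot n)\,e+(p\cdot e)\,n]-v_\nu^2\dot\rho\,e .
\end{equation}

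\subsection{Line shape and attenuation}
Put $\alpha=\max(1,2-\beta)$ and
\begin{equation}
\Gamma_\nu(q)=\gamma_\nu\,q\,\eta,\qquad
\eta=\begin{cases}
q^d\ln(1/q),&\beta=d,\\
q^\beta,&1<\beta<d,\\
q^{\beta/(2-\beta)},&0<\beta<1 .
\end{cases}
\end{equation}
For $1<\beta\le d$ the amplitude is
\begin{equation}
\gamma_\nu=\frac{\pi\kappa\,v_\nu^{d-3}}{2(2\pi)^d\bar\rho^2}\sum_{\mu=L,T}\frac1{v_\mu^{d}}
\int_{S^{d-1}}\!d\theta\;F\Big(n-\frac{v_\nu}{v_\mu}\theta\Big)\,
\Big|P^\mu(\theta)\,\mathcal V\Big(\frac{v_\nu}{v_\mu}\theta\Big)\Big|^2 .
\label{gamma1}
\end{equation}
For $\beta<d$, $F(k)\propto|k|^{\beta-d}$ is the Fourier transform of $|x|^{-\beta}$. For $\beta=d$, $F$ is the constant $|S^{d-1}|$. For $\beta<1$ the amplitude is
\begin{equation}
\gamma_\nu=\left[\frac{2\kappa\,\dot v_\nu^2}{(1-\beta)(2-\beta)\,v_\nu^{\beta}}\right]^{1/(2-\beta)} .
\label{gamma2}
\end{equation}

\begin{theorem}
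Let $0<\beta\le d$ and $\beta\ne1$. There is a frequency $\Omega_\nu(q)=v_\nu q\,[1+o(1)]$ such that the following holds as $q\to0$.

(i) In the variable $(\omega-\Omega_\nu)/(q\eta)$, the line \eqref{line} converges to the probability law with characteristic function $\exp(-|\gamma_\nu t|^\alpha/2)$. The convergence is against continuous test functions of compact support.

(ii) For every fixed $\tau$, uniformly for $0\le t\le\tau/(q\eta)$,
\begin{equation}
C_\nu(q,t)=\cos(\Omega_\nu t)\,\exp\!\big[-\tfrac12(\Gamma_\nu t)^\alpha\big]+o(1).
\label{main}
\end{equation}
\end{theorem}

For $\beta>1$, $\gamma_L$ is positive unless $\dot A=\dot B=\dot\rho=0$, and $\gamma_T$ is positive unless $\dot B=\dot\rho=0$. This follows from the term $\mu=\nu$ in Eq.~\eqref{gamma1}. For $\beta<1$, $\gamma_\nu$ is positive unless $\dot v_\nu=0$.

\section{Analytical methods}

\subsection{Elimination of the short wavelengths}
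The coefficients have fluctuations of order one, so they cannot serve as a perturbation. We first resum the static response exactly.

Rescale space and time by $q$. The incident wavevector becomes $n$ and the field becomes $g(x/q)$. We keep the names $g$ and $c$, so that now $|c(x)|\lesssim\min\{1,(q/|x|)^\beta\}$.

Let $J$ be a multiplier with a smooth, real, radial symbol $j(p)$ of compact support, with $j^2=K$ on a ball containing $|p|\le2v_L/v_T$. By Korn's inequality we can fix $K$ and the ball so large that
\begin{equation}
\mathcal N(z)=L-z\rho+J^2\quad\text{satisfies}\quad
\operatorname{Re}(u,\mathcal Nu)\gtrsim\|u\|_{H^1}^2
\end{equation}
for all $|z|\le2v_L^2$ and every realization. Define $Y=J\mathcal N^{-1}J$ and $R=1+JGJ$. The identity $G=\mathcal N^{-1}+\mathcal N^{-1}J^2G$ gives
\begin{equation}
GJ=\mathcal N^{-1}JR,\qquad R=(1-Y)^{-1}.
\label{GR}
\end{equation}
We therefore have the Dyson equation
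\begin{equation}
R=R_0+R_0WR,\qquad R_0=(1-\av Y)^{-1},\qquad W=Y-\av Y .
\label{dyson}
\end{equation}
The new potential $W$ is small at any contrast, because $Y$ averages the medium over a wavelength.

By isotropy, $\av Y=\sum_\mu y_\mu(|p|,z)P^\mu$. Homogenization (Appendix~\ref{A}) gives
\begin{equation}
1-y_\mu\longrightarrow\frac{\bar\rho\,(v_\mu^2p^2-z)}{\bar\rho\,(v_\mu^2p^2-z)+j^2},
\label{ylim}
\end{equation}
together with derivatives. Hence there is a real $E=E(q)\to v_\nu^2$ with $y_\nu(1,E)=1$. Each function $1-y_\mu(\cdot,E)$ has exactly one zero $p_\mu\to v_\nu/v_\mu$, and this zero is simple. From now on $z=E+\eta\zeta$, with $\zeta$ fixed and $\im\zeta>0$.

\begin{proposition}
There is a real constant $\Delta$ such that, in the rescaled units,
\begin{equation}
\lim_{q\to0}\eta\,G_\nu(1,E+\eta\zeta)=\frac i{\bar\rho}\int_0^\infty du\,
\exp\!\big[i(\zeta+\Delta)u-\tfrac12(2v_\nu\gamma_\nu u)^\alpha\big].
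\label{prop}
\end{equation}
\end{proposition}

Appendices~\ref{A} and \ref{B} establish the necessary bounds. Appendix~\ref{C} proves the Proposition for $\beta>1$, and Appendix~\ref{D} proves it for $\beta<1$.

\subsection{Dynamical structure factor and velocity correlation}
We now deduce the Theorem. Consider stationary vector fields with the inner product $(f,f')_\rho=\av{\rho\,f^*\!\cdot f'}$. Let $H$ be the self-adjoint operator $\rho^{-1}e^{-in\cdot x}Le^{in\cdot x}$ on this space. Then
\begin{equation}
G_\nu(1,z)=\big(e/\rho,\,(H-z)^{-1}e/\rho\big)_\rho,\qquad
C_\nu(q,t)=\big(e/\rho,\,\cos(qt\sqrt H)\,e\big)_\rho .
\end{equation}
Thus Eq.~\eqref{prop} is a limit of Stieltjes transforms of measures of bounded mass, and it implies vague convergence of these measures. Set $\Omega_\nu^2=q^2(E-\eta\Delta)$ and change variables from $\omega^2$ to $\omega$. This proves (i).

For (ii), write $e/\rho=e/\bar\rho+b$. The field $b$ is orthogonal to all constant fields. We claim that its projection on any bounded spectral interval of $H$ tends to zero. Indeed, normalized fields in such an interval have gradients of order $q$ in the original units. Their weak limits are translation invariant, hence constant by ergodicity, and so orthogonal to $b$.

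By (i), the spectral measure of the unit vector $e/\sqrt{\bar\rho}$ therefore has the same vague limit as the line. This limit has mass one, so the convergence is weak and the characteristic functions converge locally uniformly. It also follows that $(b,\cos(qt\sqrt H)e)_\rho\to0$ uniformly in $t$. This proves (ii).

\section{Results and discussion}

\subsection{The logarithmic Rayleigh law}
For $\beta>1$, Eq.~\eqref{gamma1} has the form of the Born rate of Ref.~\cite{CuiWang}. The bare moduli are replaced by homogenized ones, and their fluctuations by $\dot A\,g$, $\dot B\,g$ and $\dot\rho\,g$. With these replacements the formula is exact as $q\to0$.

For $d=\beta=2$ the angular integrals are elementary. Transverse sound obeys
\begin{equation}
\Gamma_T=\frac{\pi\kappa v_T}{4}\left[\frac{\dot B^2}{\bar B^2}\Big(1+\frac{v_T^4}{v_L^4}\Big)
+\frac{\dot\rho^2}{\bar\rho^2}\Big(1+\frac{v_T^2}{v_L^2}\Big)\right]q^3\ln\frac1q .
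\end{equation}
Isotropic $r^{-d}$ correlations thus produce the logarithm at any contrast. The $\cos4\theta/r^2$ correlations discussed for glasses \cite{Gelin,CuiZaccone} have zero angular mean and are not covered.

\subsection{Failure of Rayleigh's law at weak disorder}
The exponent need not be the one suggested by the two-point function of the moduli. Take $d=3$ and $\beta=2$, keep $B$ and $\rho$ constant, and let
\begin{equation}
M\equiv A+2B=M_0[1+\sigma a(g)] .
\end{equation}
Fix $m\ge2$. Choose a nonzero smooth function $a$ of compact support in $(0,\infty)$ with $\av{g^ka(g)}=0$ for $0\le k<m$. This is possible because there are only finitely many linear conditions.

By the Hermite expansion, the covariance of $M$ is at most $M_0^2\sigma^2\av{a^2}|c|^m=O(r^{-2m})$. It is integrable, so the Born approximation predicts $\Gamma_L=O(\sigma^2q^4)$.

For constant shear modulus, Hill's formula \cite{Hill} gives $\bar B(s)=B$ and $1/\bar M(s)=\av{1/M(g+s)}$. Gaussian integration by parts then yields
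\begin{equation}
\dot M/\bar M=-\bar M\av{g/M}=-\sigma^2\av{g\,a^2}+O(\sigma^3).
\end{equation}
Here $\av{g\,a^2}>0$, by the choice of support. Inserting $F(k)=2\pi^2/|k|$ in Eq.~\eqref{gamma1}, we obtain
\begin{equation}
\Gamma_L=\frac\pi2\,\kappa v_L\Big(\frac{\dot M}{\bar M}\Big)^2q^3
=\frac\pi2\,\kappa v_L\big[\av{g\,a^2}^2\sigma^4+O(\sigma^5)\big]\,q^3 .
\end{equation}
For every small $\sigma\neq0$ the attenuation is therefore cubic. The modulus correlations in this example can decay faster than any prescribed power.

\subsection{Slowly decaying correlations}
For $\beta<1$ and $\dot v_\nu\neq0$, the integral in Eq.~\eqref{gamma1} diverges in the forward direction. The Theorem replaces it by the compressed exponential
\begin{equation}
C_\nu(q,t)=\cos(\Omega_\nu t)\exp\left[-\frac{\kappa\,\dot v_\nu^2\,q^2\,t^{2-\beta}}{(1-\beta)(2-\beta)\,v_\nu^\beta}\right]+o(1).
\end{equation}
The decay comes from the random phase $q\dot v_\nu\int_0^tg\,dt'$ accumulated along a straight ray. Appendix~\ref{D} shows that diffraction, mode conversion and small-scale scattering do not alter it. The line is not Lorentzian, so the damped-oscillator fit does not apply in this regime.

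\section{Conclusion}
We have obtained the asymptotic sound line of an elastic medium with non-integrable Gaussian correlations, to all orders in the disorder. It is Lorentzian for $1<\beta\le d$ and a stable law of index $2-\beta$ for $\beta<1$. Its width is fixed by the tail of the covariance and by static homogenized data.

Several cases lie outside the proof. We have not treated $\beta=1$, where every scale up to the mean free path contributes equally. We have also not treated $\beta>d$, anisotropic ensembles or internal stresses. If $\gamma_\nu=0$, the Theorem says only that the line is narrower than $q\eta$.

\appendix

\section{Local estimates and Gaussian inequalities}\label{A}

\subsection{Locality}
We write $[x]=(1+|x|^2)^{1/2}$, and $N$ is an arbitrarily large integer. Implicit constants may depend on the law of the medium, on $\zeta$ and on $N$, but not on $q$.

Conjugation by the weight $[\vartheta(x-y)]^{\pm N}$ changes the quadratic forms of $\mathcal N$ and $L-z\rho$ by $O(\vartheta)\|u\|_{H^1}^2$. This is the Combes--Thomas argument. Hence $\mathcal N^{-1}:H^{-1}\to H^1$ is bounded in these weighted spaces for small $\vartheta$. Likewise $G$ is $O(1/\im z)$ in them for $\vartheta\ll\im z$. In particular $|Y(x,y)|\lesssim[x-y]^{-N}$ for every realization.

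For a random variable, $X\prec a$ means $\av{|X|^k}^{1/k}\le C_{k,\delta}\,q^{-\delta}a$ for all $k$ and all $\delta>0$. This bound is preserved by taking the maximum of polynomially many (in $1/q$) variables.

All operators below are \emph{local}. By this we mean that, for some $n_0$, the norm of the block between two unit cubes at distance $r$ has $L^k$ norm $\lesssim q^{-n_0}[q^{n_0}r]^{-N}$ for every $k$. For a local operator, $\|X\|\prec a$ means $\|1_\Lambda X1_\Lambda\|\prec a$ for every ball $\Lambda$ whose radius is a fixed power of $1/q$.

Inserting the indicator of a sufficiently large such ball between two local operators causes an error smaller than any power of $q$. This has the following consequences.
\begin{itemize}
\item The bounds $\prec$ multiply, and suprema over positions need only be taken over $\Lambda$.
\item They pass to averages. For a multiplier they bound the symbol, as one sees by testing on wave packets.
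\item If $X=X_0+X_1X$ with $\|X_0\|\prec a$ and $\|X_1\|\prec q^\delta$ for some $\delta>0$, then a finite iteration gives $\|X\|\prec a$.
\end{itemize}

\subsection{Pointwise bound}
Let $\mathcal Du=(\nabla u,u)$ and $V=\operatorname{diag}(\mathsf C(g),-z\rho(g))$, so that $\mathcal N=\mathcal D^*V\mathcal D+J^2$. Put $U=\mathcal D\mathcal N^{-1}J$ and $\tilde U=U(\bar z)$.

\begin{lemma}\label{L1}
The kernels of $U$ and $\tilde U$ are bounded by $\mathcal M_N(x)[x-x']^{-N}$. The field $\mathcal M_N$ is stationary, its moments are bounded uniformly in $q$, and $\sup_\Lambda\mathcal M_N\prec1$.
\end{lemma}

\begin{proof}
We use Theorem 1 of Ref.~\cite{GNO} and the moment bounds proved there for Gaussian coefficients with algebraically decaying covariance. Both apply to elasticity. In the original units, they provide a stationary radius $r_*(x)$ with finite moments of all orders and the following property. If $Lu=0$ in the ball of radius $r$ about $x$, then the mean of $|\nabla u|^2$ over any concentric ball with radius in $[r_*,r]$ is at most a constant times its mean over the whole ball.

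Below the scale $r_*$ we use the interior Schauder estimate. This gives, for all $r>0$,
\begin{equation}
|\nabla u(x)|^2\le\mathcal M(x)^2\,r^{-d}\!\int_{|y-x|<r}|\nabla u|^2 .
\label{mv}
\end{equation}
The supremum of $\mathcal M$ on a unit ball is bounded by a polynomial in $r_*$ and the local supremum of $|\nabla g|$, so it has all moments. Equation \eqref{mv} is invariant under rescaling.

Now let $u$ be a column of the kernel of $\mathcal N^{-1}J$ with source point $x'$. Then $Lu=f$, where $f$ is the sum of $z\rho u-J^2u$ and a column of the kernel of $J$. On the ball of radius 2 about $x$, the weighted bounds and the embedding $H^1\subset L^4$ give
\[
\|u\|_{H^1}+\|f\|_{L^4}\lesssim[x-x']^{-N}.
\]
Split $f$ on the unit ball into pieces $f_r$ supported in dyadic annuli of radius $r$. Solve $Lu_r=f_r$ in the unit ball with zero boundary data. The energy estimate gives
\[
\|\nabla u_r\|_2\lesssim\|f_r\|_{6/5}\lesssim r^{7d/12}\|f\|_4 .
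\]
Since $Lu_r=0$ inside the annulus, Eq.~\eqref{mv} gives $|\nabla u_r(x)|\lesssim\mathcal M(x)\,r^{d/12}\|f\|_4$. This is summable in $r$. Applying Eq.~\eqref{mv} to $u-\sum_ru_r$ completes the bound on $\nabla u(x)$. Finally, Morrey's inequality bounds $|u(x)|$ by the local norms $\|u\|_2+\|\nabla u\|_4$.
\end{proof}

\subsection{The vertex and its limit}
Let $D$ denote the derivative with respect to $g$ in a direction $h$. Then
\begin{equation}
DY[h]=-\tilde U^*V'hU=\int h(x)\,w_x\,dx,\qquad DU[h]=-\mathcal TV'hU,
\label{der}
\end{equation}
where $\mathcal T=\mathcal D\mathcal N^{-1}\mathcal D^*$ is bounded on $L^2$. The kernel of $w_x$ is
\[
w_x(x_1,x_2)=-\tilde U(x,x_1)^*V'(x)U(x,x_2).
\]
By Lemma~\ref{L1} it decays rapidly in both $x_1-x$ and $x_2-x$. Let $\Phi(p,p')$ be the Fourier kernel of $\av{w_0}$. It is smooth and compactly supported, uniformly in $q$.

The homogenization theorem with correctors \cite{JKO} states that, for a Schwartz function $f$,
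\[
Uf-(\mathsf E\nabla\bar u,\bar u)\to0\quad\text{in mean square},\qquad \bar u=\bar{\mathcal N}^{-1}Jf .
\]
Here $\bar{\mathcal N}$ is built from the homogenized coefficients. The deterministic term $J^2$ is of lower order and does not affect the theorem.

The kernel bounds and analyticity in $z$ upgrade convergence of the symbols to convergence with all derivatives. This proves Eq.~\eqref{ylim}. With Eq.~\eqref{dotC} it also identifies the limit of $\Phi$. On the shell $|p|=p_\mu$ the symbol of $\bar{\mathcal N}$ on the range of $P^\mu$ tends to $K$, so
\begin{equation}
P^\mu(p)\,\Phi(p,n)\,e\longrightarrow-K^{-1}P^\mu(p)\,\mathcal V(p).
\label{Philim}
\end{equation}

\subsection{Gaussian inequalities}
Let $h$ and $g'$ be independent copies of $g$. Pisier's inequality \cite{Pisier}, combined with the noncommutative Khintchine inequality \cite{LP}, gives for even $k$
\begin{equation}
\av{\operatorname{Tr}|X-\av X|^k}\le C_k\,\av{\operatorname{Tr}M_1^{k/2}+\operatorname{Tr}M_2^{k/2}},
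\label{nck}
\end{equation}
where $M_1=\av{DX[h]^*DX[h]}_h$ and $M_2=\av{DX[h]DX[h]^*}_h$. This includes scalar $X$. If the traces of $M_1,M_2$ are polynomially bounded and their norms are $\prec a^2$, then taking $k$ large gives $\|X-\av X\|\prec a$.

We also use the covariance identity \cite{HPS}
\begin{equation}
\av{(X-\av X)X'}=\int_0^1dt\,\av{DX(g^t)[h]\,DX'(g)[h]},\qquad g^t=tg+\sqrt{1-t^2}\,g' .
\label{covid}
\end{equation}

Finally, we decompose the covariance. Let $\chi$ be a smooth radial cutoff, equal to 1 for $|x|\le1/2$ and to 0 for $|x|\ge1$. Write $c=\sum_\ell c_\ell$ over powers of two $\ell\ge q$. Here $c_\ell=c\,\{\chi(x/\ell)-\chi(2x/\ell)\}$, except that the lowest piece is $c\,\chi(x/\ell)$. Put $\sigma_\ell^2=(q/\ell)^\beta$. Equation \eqref{cov} gives
\begin{equation}
|\hat c_\ell(k)|\lesssim\sigma_\ell^2\,\ell^d\,[\ell k]^{-2d-2}\propto\sigma_\ell^2\,\ell^{-d}\,|\hat\phi_\ell(k)|^2,\qquad\phi_\ell(x)=e^{-|x|/\ell}.
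\label{chat}
\end{equation}
Let $\phi_{\ell,y}=\phi_\ell(\cdot-y)$. By Plancherel's theorem, every Hilbert-space valued function $f$ satisfies
\begin{equation}
\int|\hat c_\ell(k)|\,\|\hat f(k)\|^2dk\lesssim\sigma_\ell^2\,\ell^{-d}\int dy\,\Big\|\int\phi_{\ell,y}\,f\,dx\Big\|^2 .
\label{planch}
\end{equation}

\section{A priori bound on the Green function}\label{B}
Let $Q$ be the scalar multiplier with
\begin{equation}
Q(p)^2=1+\sum_\mu\big\{(p^2-p_\mu^2)^2+\eta^2\big\}^{-1/2}.
\end{equation}
By Eq.~\eqref{ylim}, $|R_0(p)|\lesssim Q(p)^2$.

\begin{lemma}\label{L2}
$\|Q^{-1}RQ^{-1}\|\prec1$.
\end{lemma}

\begin{proof}
For $\ell\ge1$, the trace lemma \cite{AH} bounds the integral of $|\hat f|^2$ over a sphere of radius comparable to 1 by $C\ell\,\|[x/\ell]^Nf\|^2$. Integrating over the radius gives $\|Q[x/\ell]^{-N}\|^2\prec\ell$. We also have $\|Q\|^2\lesssim1/\eta$.

Use the weighted bounds on $U$ for $\ell\ge1$, and Lemma~\ref{L1} for $\ell<1$. This gives
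\begin{equation}
\|\phi_{\ell,y}^{1/2}UQ\|^2\prec m(\ell)\equiv\min(\ell^d,\ell,1/\eta),
\label{m}
\end{equation}
and the same bound for $\tilde U$. By Eq.~\eqref{der},
\[
\|Q\,DY[\phi_{\ell,y}]f\|^2\prec m(\ell)\,\|\phi_{\ell,y}^{1/2}Uf\|^2 .
\]
Integrate this over $y$ and use Eq.~\eqref{planch}. For $f$ supported in $\Lambda$ we obtain
\begin{equation}
\int|\hat c_\ell(k)|\,\|Q\,DY[e^{ik\cdot x}]f\|^2dk\prec\sigma_\ell^2\,m(\ell)\,\|f\|^2 .
\label{key}
\end{equation}
The same holds for $DY^*$. The random constants do not depend on $f$, and they are deterministic for $\ell\ge1$.

Apply Eq.~\eqref{nck} to $X=1_\Lambda QYQ1_\Lambda$. The traces are polynomially bounded because $UQ1_\Lambda$ is Hilbert--Schmidt. The result is
\begin{equation}
\|QWQ\|^2\prec\eta^{-1}\sum_\ell\sigma_\ell^2\,m(\ell)\prec
\begin{cases}q^\beta/\eta,&1<\beta\le d,\\ q^\beta\eta^{\beta-2},&\beta<1.\end{cases}
\label{QWQ}
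\end{equation}

So far we have not used the particular value of $\eta$. Take $\eta'=q^{-\delta}\eta$ with small $\delta>0$, and mark by a prime the objects defined with $\eta'$ and $z'=E+i\eta'$. Then $\|Q'W'Q'\|\prec q^{\delta/2}$. Iterating Eq.~\eqref{dyson} gives $\|Q'^{-1}R'Q'^{-1}\|\prec1$.

To return to $z$, use the resolvent identity twice, together with Eq.~\eqref{GR}:
\begin{equation}
R=R'+R'ZR',\qquad Z=J\mathcal N'^{-1}\big\{(z-z')\rho+(z-z')^2\rho\,G(z)\rho\big\}\mathcal N'^{-1}J .
\end{equation}
Here $\|Z\|\lesssim\eta'^2/\eta$ and $\|Q'\|^2\lesssim1/\eta'$. Since $Q'\le Q$, we get $\|Q^{-1}RQ^{-1}\|\prec\eta'/\eta=q^{-\delta}$. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{Lorentzian line for $1<\beta\le d$}\label{C}
Let $\Pi$ be a smooth radial multiplier of compact support with $\Pi J=J$. For $X=R$, $\av R$ or $R_0$, we write $X(x,y)$ for the kernel of $\Pi X\Pi$. Only these kernels will enter, because $w_x=\Pi w_x\Pi$.

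\subsection{Two concentration estimates}

\begin{lemma}\label{L3}
Uniformly in $x$ and $y$, $|R(x,y)-\av{R(x,y)}|\prec q^{\lambda_1}$, where $\lambda_1=\beta(\beta-1)/(4d-4)$.
\end{lemma}

\begin{proof}
An entry of the kernel has the form $(f',Rf)$, where $f,f'$ are columns of the kernel of $\Pi$. They satisfy $\|Qf\|,\|Qf'\|\prec1$. Since $DR=R\,DY\,R$, the derivative of this entry is $-\int h\,u_2^*V'u_1$, with $u_1=URf$ and $u_2=\tilde UR^*f'$.

The Stein--Tomas theorem \cite{Stein} says that Fourier extension from a sphere is bounded from $L^2$ to $L^6$ for $d=2,3$. Cauchy--Schwarz in the radial variable then gives $\|\Pi Q\|_{L^2\to L^6}\prec1$. Lemmas~\ref{L1} and \ref{L2} and Eq.~\eqref{m} now yield
\begin{equation}
\|u_i\|_2^2\prec\eta^{-1},\qquad\|\phi_{\ell,y}^{1/2}u_i\|_2^2\prec\ell,\qquad\|u_i\|_6\prec1 .
\end{equation}
In particular $\|u_i\|_4^4\le\|u_i\|_2\|u_i\|_6^3\prec\eta^{-1/2}$.

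We estimate the right side of Eq.~\eqref{planch} in two ways, by Young's inequality and by Cauchy--Schwarz. This gives
\begin{equation}
\Big\langle\Big|\int h\,u_2^*V'u_1\Big|^2\Big\rangle_h
\prec\sum_\ell\sigma_\ell^2\min\big(\ell^d\eta^{-1/2},\,\ell\,\eta^{-1}\big)
\prec\frac{q^\beta}\eta\,\eta^{(\beta-1)/(2d-2)} .
\end{equation}
The last step follows by splitting the sum at $\ell^{d-1}=\eta^{-1/2}$. Equation \eqref{nck} completes the proof.
\end{proof}

\begin{lemma}\label{L4}
For fixed $x_1,x_2$ and all $\varphi\in L^2$,
\[
\Big\langle\Big|\int\varphi(x)\,Dw_x(x_1,x_2)[h]\,dx\Big|^2\Big\rangle_h\prec q^\beta\|\varphi\|_2^2 ,
\]
with a random constant independent of $\varphi$.
\end{lemma}

\begin{proof}
The derivative acts on $V'$, $U$ or $\tilde U$, and each term has the form $\int hf$. In the first term, $f=-\varphi\,\tilde U(\cdot,x_1)^*V''U(\cdot,x_2)$. In the second, by Eq.~\eqref{der},
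\[
f=\big\{\mathcal T^*\big(\bar\varphi\,V'^*\tilde U(\cdot,x_1)\big)\big\}^*\,V'U(\cdot,x_2).
\]
The third term is analogous.

By Lemma~\ref{L1}, the $L^2$ and $L^\infty$ norms of $U(\cdot,x_2)$ and $\tilde U(\cdot,x_1)$ are $\prec1$. Hence $\|f\|_1+\|f\|_2\prec\|\varphi\|_2$ in every case. Finally, Eq.~\eqref{chat} gives
\[
\int\hat c\,|\hat f|^2\lesssim\sum_{\ell\le1}\sigma_\ell^2\ell^d\,\|f\|_2^2+\sum_{\ell>1}\sigma_\ell^2\,\|f\|_1^2\prec q^\beta\|\varphi\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Closed equation for the average}
Write $w^t_x=w_x(g^t)$ and define
\begin{equation}
\Theta[c,X]=\int_0^1dt\iint c(x-y)\,\av{w^t_x}_{g'}\,X\,w_y\,dx\,dy .
\end{equation}
Equations \eqref{dyson} and \eqref{covid} give the exact identity
\begin{equation}
R_0^{-1}\av R=1+\av{\Theta[c,R]\,R}.
\label{exact}
\end{equation}
Let $\ell_0\simeq q^{-\delta_0}$ be a power of two, with $0<\delta_0\le\lambda_1/(5d)$. Put $c_S=\sum_{\ell\le\ell_0}c_\ell$. This function is supported in $|x|\le\ell_0$, and $\|c_S\|_1\prec q^\beta\ell_0^d$. For a deterministic multiplier $X$, let $\Sigma[X]=\av{\Theta[c_S,X]}$. We replace $\Theta[c,R]$ by $\Sigma[\av R]$ in three steps.

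(a) Write $c_\ell$ as a Fourier integral and insert $R=Q(Q^{-1}RQ^{-1})Q$. Cauchy--Schwarz, Lemma~\ref{L2} and Eq.~\eqref{key} give $\|\Theta[c_\ell,R]\|\prec\sigma_\ell^2m(\ell)$. Therefore
\[
\|\Theta[c,R]\|\prec q^\beta,\qquad\|\Theta[c-c_S,R]\|\prec q^\beta\ell_0^{1-\beta}.
\]

(b) Lemmas~\ref{L1} and \ref{L3} and the Schur test give $\|\Theta[c_S,R-\av R]\|\prec q^{\beta+\lambda_1}\ell_0^d$.

(c) The kernel of $\Theta[c_S,\av R]$ at $(x_1,x_2)$ is an integral of
\[
c_S(x-y)\,w^t_x(x_1,x_3)\,\av{R(x_3,x_4)}\,w_y(x_4,x_2).
\]
Up to an error smaller than any power of $q$, we may restrict $x_2,x_3,x_4$ to distance $3\ell_0$ from $x_1$. By Lemma~\ref{L2}, $|\av{R(x_3,x_4)}|\prec1$.

Now apply Eq.~\eqref{nck} to this kernel. When the derivative acts on $w_y$, use Lemma~\ref{L4} with $\varphi(y)=\int c_S(x-y)w_x^t(x_1,x_3)\,dx$, for which $\|\varphi\|_2\prec\|c_S\|_1$. The derivative of $w_x^t$ is treated in the same way. The integrals over $x_3,x_4$ and the Schur test each cost $\ell_0^d$. Hence
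\[
\|\Theta[c_S,\av R]-\Sigma[\av R]\|\prec q^{3\beta/2}\ell_0^{4d}.
\]

Since $\lambda_1\le\beta/4$, the three errors are $\prec q^{\beta+\lambda}$, with $\lambda=(\beta-1)\delta_0$. Also $\|R\|\lesssim1/\eta$. All averaged operators are diagonal in the polarizations, so Eq.~\eqref{exact} becomes
\begin{equation}
\av R_\mu\,(1-y_\mu-\Sigma_\mu)=1+O_\prec(q^\lambda),\qquad\Sigma=\Sigma[\av R],
\label{closed}
\end{equation}
uniformly in $p$. Step (a) gives $|\Sigma|\prec q^\beta$, and the kernel bounds give $|\nabla_p\Sigma|\prec q^\beta\ell_0^{d+1}$.

\subsection{Removal of self-consistency}
We next show that
\begin{equation}
|\av{R(x,y)}-R_0(x,y)|\prec q^\lambda[x-y].
\label{loclaw}
\end{equation}
Put $\xi=|p|-p_\mu$. For $|\xi|>\eta^{1/2}$ we have $|1-y_\mu|\gtrsim\eta^{1/2}$. Equation \eqref{closed} then gives $\av R_\mu=R_{0,\mu}\{1+O_\prec(q^\lambda)\}$.

For $|\xi|\le\eta^{1/2}$ we have
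\begin{equation}
1-y_\mu-\Sigma_\mu=a\xi-b+O_\prec(\xi^2+\eta\,\ell_0^{d+1}|\xi|).
\end{equation}
Here $a=-\partial_{|p|}y_\mu(p_\mu,E)$ is positive and of order one, and $|b|\prec\eta$.

We need a lower bound on $\im b$. The Ward identity gives
\[
\im R=(\im z)\,JG^*\rho\,GJ\gtrsim\eta\,(R-1)^*(R-1).
\]
Averaging yields $\im\av R_\mu\gtrsim\eta\,|\av R_\mu-1|^2$. At $\xi=0$, Eq.~\eqref{closed} shows that $\av R_\mu=-\{1+O_\prec(q^\lambda)\}/b$, which is large. It follows that $\im b\gtrsim\eta$.

Consequently $|\xi|+\eta\prec|a\xi-b|$, and $\av R_\mu=(a\xi-b)^{-1}\{1+O_\prec(q^\lambda)\}$ in this range. Moreover,
\begin{equation}
\int_{|\xi|\le\eta^{1/2}}\frac{d\xi}{a\xi-b}=\frac{i\pi}a+O_\prec(\eta^{1/2}).
\end{equation}
The same statements hold for $R_0$, with the same $a$. A $C^1$ test function varies by $O(\eta^{1/2})$ over this interval, and the integral of $|R_0|$ over compact sets is $\prec1$. Testing against the symbol of $\Pi^2$ times $e^{ip\cdot(x-y)}$ proves Eq.~\eqref{loclaw}.

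The estimate \eqref{loclaw} does not involve $\ell_0$. We may therefore fix its exponent $\lambda$ and use Eq.~\eqref{closed} again with an arbitrarily small $\delta_0$. Then $\Sigma[\av R]-\Sigma[R_0]\prec q^{\beta+\lambda}\ell_0^{d+1}$, which is $o(\eta)$. Hence
\begin{equation}
\av R_\nu\,\{1-y_\nu-\Sigma_\nu[R_0]\}=1+o(1)\qquad\text{at }p=n .
\label{closed2}
\end{equation}

\subsection{Evaluation of the self-energy}
In terms of Fourier kernels,
\begin{equation}
\Sigma_\nu[R_0]=\int_0^1dt\int dx\,c_S(x)\int\frac{dp}{(2\pi)^d}\,
e\cdot\av{\hat w^t_x(n,p)\,R_0(p)\,\hat w_0(p,n)}\,e .
\end{equation}
We split $w_x^t$ into its mean and its fluctuation. We will use the Plemelj bound $|\int\varphi R_0\,dp|\lesssim\|\varphi\|_{C^1}$, valid for $\varphi$ supported in a fixed ball.

\emph{Fluctuation.} Fix a small $\delta>0$ and let $\ell_1=q^{1-\delta}$. By the uniform moment bounds in Lemma~\ref{L1}, the region $|x|\le\ell_1$ contributes at most $C\int_{|x|\le\ell_1}|c|$. This is $o(\eta)$ for $\beta<d$. For $\beta=d$ it is $O(\delta\eta)+o(\eta)$.

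For $|x|>\ell_1$, apply Lemma~\ref{L4} and Eq.~\eqref{nck} with $\varphi=c_S1_{|x|>\ell_1}$. Its norm satisfies $\|\varphi\|_2\prec q^\beta(\ell_1^{d/2-\beta}+\ell_0^{d/2})$, and
\[
q^{\beta/2}\ell_1^{d/2-\beta}=q^{(1-\delta)(d-\beta)/2+\delta\beta/2}\le q^{\delta/2}.
\]
The integrals over the two kernel arguments cost $\ell_0^{2d}$. The contribution is therefore $\prec q^{\beta+\delta/2}\ell_0^{3d}$. This is $o(\eta)$ when $\delta_0<\delta/(7d)$.

\emph{Mean.} This part equals $\sum_{\ell\le\ell_0}\int c_\ell\,I_q\,dx$, where
\begin{equation}
I_q(x)=\int\frac{dp}{(2\pi)^d}\,e^{i(p-n)\cdot x}\,e\cdot\Phi(n,p)R_0(p)\Phi(p,n)\,e .
\end{equation}
By the Plemelj formula, $I_q$ converges locally uniformly, with its gradient, to a function $I_0$ independent of $\zeta$. In the limit,
\[
R_0\to1+\sum_\mu\frac{j^2P^\mu}{\bar\rho\,(v_\mu^2p^2-v_\nu^2-i0)} .
\]

For $\ell\ge1$, the integral of $|\hat c_\ell(n-p)|$ over a sphere near a shell is $\lesssim\sigma_\ell^2\ell$. The corresponding integral of its gradient is $\lesssim\sigma_\ell^2\ell^2$. Splitting the radial integral at $|\xi|=1/\ell$ gives
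\begin{equation}
\Big|\int c_\ell\,I_q\,dx\Big|\lesssim q^\beta\ell^{1-\beta}\ln(2\ell).
\end{equation}
This is summable over $\ell\ge1$ because $\beta>1$.

For $\beta<d$, $c(x)/q^\beta\to\kappa|x|^{-\beta}$ in $L^1_{\rm loc}$. The mean part divided by $\eta$ therefore has a limit $\Sigma_*$. For $\beta=d$, the scales $\ell\ge1$ give $O(q^d)$, and the smaller scales give $\Sigma_*=\kappa|S^{d-1}|\,I_0(0)$.

In both cases $\Phi(n,p)=\Phi(p,n)^*$ in the limit, so only the delta functions contribute to the imaginary part. Equation \eqref{Philim} gives
\begin{equation}
K\im\Sigma_*=\frac{\pi\kappa}{\bar\rho}\sum_\mu\int\frac{dp}{(2\pi)^d}\,F(n-p)\,|P^\mu\mathcal V(p)|^2\,\delta(v_\mu^2p^2-v_\nu^2)=\bar\rho\,v_\nu\gamma_\nu .
\end{equation}

Finally, $1-y_\nu(1,z)=-\eta\zeta\{\bar\rho/K+o(1)\}$, and $\av R_\nu=1+KG_\nu$ at $p=n$. Let $q\to0$ and then $\delta\to0$ in Eq.~\eqref{closed2}. We obtain
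\[
\eta\,G_\nu\to-\frac1{\bar\rho\,(\zeta+\Delta+iv_\nu\gamma_\nu)},\qquad\Delta=\frac{K\operatorname{Re}\Sigma_*}{\bar\rho}.
\]
This is Eq.~\eqref{prop} with $\alpha=1$.

\section{Stable line for $\beta<1$}\label{D}
In this case $q^\beta=\eta^{2-\beta}$. Fix $\delta>0$ with $4\delta<\beta/(2-\beta)$, and put $\ell_0=q^\delta/\eta$. Write $g=g_L+g_S$, where the independent fields $g_L$ and $g_S$ carry the wavevectors $|k|\le1/\ell_0$ and $|k|>1/\ell_0$. By Eq.~\eqref{chat},
\begin{equation}
\sup_\Lambda|\nabla^mg_L|\prec\sigma\,\ell_0^{-m},\qquad\sigma=(q/\ell_0)^{\beta/2}=\eta\,q^{-\delta\beta/2}.
\label{gL}
\end{equation}
The spectral density of $g_S$ is bounded by a constant times the sum of the majorants \eqref{chat} over $\ell\le2\ell_0$.

\subsection{Separation of scales}
Split $W=W_S+W_L$, with $W_S=Y-\av Y_{g_S}$. Apply Eq.~\eqref{nck} to $g_S$ at fixed $g_L$, and then average over $g_L$. The derivation of Eq.~\eqref{QWQ} gives
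\begin{equation}
\|QW_SQ\|^2\prec q^\beta\ell_0^{1-\beta}/\eta=q^{\delta(1-\beta)}.
\label{WS}
\end{equation}

By Eq.~\eqref{der} and the weighted bounds, $\|D^2Y[h,h']\|\lesssim\sup|h|\,\sup|h'|$ locally, for every background field. Expand $Y(g_S+g_L)$ to first order in $g_L$ and average over $g_S$. The full average $\av Y$ differs from $\av{Y(g_S)}$ by $O_\prec(\sigma^2)$. The operators $\av{DY(g_S)}$ and $\av{DY(g)}$ differ by $O_\prec(\sigma)$. Hence
\begin{equation}
W_L=\int g_L(x)\,\av{w_x}\,dx+O_\prec(\sigma^2).
\label{WL}
\end{equation}

\subsection{Approximate solution}
Near $p=n$,
\[
1-y_\nu=a\,n\cdot(p-n)-b\,\eta\zeta+O(|p-n|^2+\eta^2),
\]
with real coefficients $a\to2\bar\rho v_\nu^2/K$ and $b\to\bar\rho/K$. By isotropy, $\Phi(n,n)e=\Phi_\nu e$ at $z=E$, with $\Phi_\nu$ real. Equation \eqref{Philim} gives $\Phi_\nu\to-2\bar\rho v_\nu\dot v_\nu/K$.

The transport equation $(-ia\,n\cdot\nabla-b\eta\zeta-\Phi_\nu g_L)f=1$ has the solution
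\begin{equation}
f(x)=\frac ia\int_0^\infty ds\,\exp\Big\{\frac ia\Big(b\eta\zeta s+\Phi_\nu\int_0^sg_L(x-s'n)\,ds'\Big)\Big\}.
\label{f}
\end{equation}
We have $|f|\lesssim1/\eta$. By Eq.~\eqref{gL}, $|\nabla^mf|\prec\eta^{-1}(\eta q^{-2\delta})^m$ for $m=1,2$.

Let $\psi_0$ be a normalized wave packet $e\,e^{in\cdot x}$ with a smooth, compactly supported envelope of width $\eta^{-3}$. Let $\Pi_\nu$ be the projector $P^\nu(p)$ times a smooth cutoff equal to 1 near $p=n$. Put $\psi=\Pi_\nu(f\psi_0)$.

We apply $1-\av Y-W_L$ to $\psi$. Expand the symbol $(1-y_\nu)\Pi_\nu e$ about $p=n$, and use Eq.~\eqref{WL} with the rapid decay of $\av{w_x}$. The leading terms reproduce the transport equation. The remaining terms are bounded by
\[
|\nabla^2f|,\qquad\sigma|\nabla f|,\qquad(\sigma/\ell_0+\sigma^2+\eta^3)\,|f| .
\]
Therefore
\begin{equation}
(1-\av Y-W_L)\psi=\psi_0+r,\qquad\|r\|\prec\eta\,q^{-4\delta}=o(1).
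\end{equation}
Equivalently, $\psi=R(\psi_0+r)-RW_S\psi$.

Multiply this identity by $Q^{-1}$ and iterate, using Lemma~\ref{L2} and Eq.~\eqref{WS}. We get $\|Q^{-1}\psi\|\prec\eta^{-1/2}$. Substituting back gives
\begin{equation}
\eta\,\|\psi-R\psi_0\|\prec\eta\,q^{-4\delta}+q^{\delta(1-\beta)/2},
\end{equation}
which tends to zero as a power of $q$.

Take the inner product with $\psi_0$ and average. The symbol of $\av R$ has gradient $O(\eta^{-2})$, so the finite width of the packet is negligible. We conclude that
\begin{equation}
\eta\,\av R_\nu=\eta\av f+o(1)\qquad\text{at }p=n .
\end{equation}

\subsection{Average of the phase}
Put $s=\tau/\eta$ in Eq.~\eqref{f}. The integral of the full field $g$ along a segment of length $s$ has variance
\begin{equation}
2\int_0^s(s-s')\,c(s'n)\,ds'\longrightarrow\frac{2\kappa\,\tau^{2-\beta}}{(1-\beta)(2-\beta)} .
\end{equation}
The contribution of $g_S$ to this variance is
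\[
\lesssim s\sum_{\ell\le2\ell_0}\sigma_\ell^2\,\ell\lesssim\tau\,q^{\delta(1-\beta)}\to0 .
\]
So $g_L$ has the same limiting variance. The phase in Eq.~\eqref{f} is Gaussian, with $\Phi_\nu/a\to-\dot v_\nu/v_\nu$ and $b/a\to1/(2v_\nu^2)$. Dominated convergence gives
\begin{equation}
\eta\,G_\nu\to\frac{i}{2\bar\rho v_\nu^2}\int_0^\infty d\tau\,
\exp\Big\{\frac{i\zeta\tau}{2v_\nu^2}-\frac{\kappa\,\dot v_\nu^2\,\tau^{2-\beta}}{v_\nu^2(1-\beta)(2-\beta)}\Big\}.
\end{equation}
With $\tau=2v_\nu^2u$, this is Eq.~\eqref{prop} with $\Delta=0$, $\alpha=2-\beta$ and $\gamma_\nu$ given by Eq.~\eqref{gamma2}.

\end{document}
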